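\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[top=3.2cm,bottom=3.8cm,left=3cm,right=2cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
{\Large\bf Banach's isometric conjecture fails in finite codimension}
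\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vskip 15pt
\begin{center}
\begin{minipage}{14cm}
{\bf Abstract.}
By the recent solution of Banach's isometric conjecture, a normed space of finite dimension at least three with mutually isometric hyperplanes is a Hilbert space. We show that this is false for separable spaces of infinite dimension. Every Banach space with separable dual is $1$-complemented in a separable space that is linearly isometric to each of its closed subspaces of finite codimension, and to each of its quotients by finite-dimensional subspaces. Moreover, $\ell_2$ contains symmetric convex bodies, arbitrarily close to the ball, that are not ellipsoids but are congruent to all their central sections and orthogonal projections of finite codimension. The proof uses a Fra\"iss\'e-type construction and a dimension-free correction of almost isometries.
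\end{minipage}
\end{center}

\vskip 20pt
\section{\bf Introduction}\label{sec:introduction}

Banach's isometric conjecture \cite[Remarks on Chapter~XII]{Banach} states that a Banach space $X$ is a Hilbert space as soon as its subspaces of one finite dimension $n$, with $2\leq n<\dim X$, are mutually isometric. The decisive case is $\dim X=n+1$, where the hypothesis concerns the hyperplanes of $X$. In this form the question makes sense in every dimension.

\begin{problem}\label{prob:main}
Let $X$ be a separable real or complex Banach space, and let $m\geq1$ be an integer with $\dim X\geq m+2$. Suppose that any two closed subspaces of $X$ of codimension $m$ are linearly isometric. Is $X$ a Hilbert space?
\end{problem}

For $\dim X<\infty$, Problem~\ref{prob:main} is equivalent to Banach's conjecture, and the answer is now known to be positive. Partial results were obtained by Auerbach, Mazur and Ulam \cite{AMU}, Gromov \cite{Gromov}, Bor, Hern\'andez-Lamoneda, Jim\'enez-Desantiago and Montejano \cite{BHJM}, and Ivanov, Mamaev and Nordskova \cite{IMN}. Lu and Yang \cite{LY} completed the real case, and Dai, Deng, Shi, Wu and Yang \cite{DDSWY} adapted their method to the complex case. Under the stronger hypothesis that the central sections of the unit ball are congruent, the result goes back to Schneider \cite{Schneider}.

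In infinite dimension, Problem~\ref{prob:main} is closely related to Mazur's rotation problem, which asks whether a separable Banach space must be a Hilbert space if its isometry group is transitive on the unit sphere; see \cite{CFR}. Such a space is smooth. If it is also reflexive, then every closed hyperplane is parallel to a tangent hyperplane of the sphere, and so all closed hyperplanes are isometric. A positive answer to Problem~\ref{prob:main} would therefore solve Mazur's problem for reflexive spaces.

Several known examples come close to a negative answer. Let $1<p<\infty$ and $p\neq2$. The description of the orbits in Lebesgue spaces \cite[Section~1]{CFR} shows that the hyperplanes of $L_p[0,1]$ fall into at most two isometry classes, and that those of an uncountable $\ell_p$-sum of copies of $L_p[0,1]$ form a single class. The latter space is not separable. The closest result in the separable case that we know of appears in Casazza's survey \cite[Proposition~3.5]{Casazza}. For every $\varepsilon>0$, each space with separable dual embeds in a space with separable dual that is $(1+\varepsilon)$-isomorphic to all its subspaces of finite codimension. That construction treats a dense sequence of functionals and reaches the others by approximation, which is the source of the $\varepsilon$.

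We obtain exact isometries for all subspaces. This answers Problem~\ref{prob:main} negatively, for all $m$ at once and over both fields.

\begin{theorem}\label{thm:main}
Let $Z$ be a real or complex Banach space with separable dual. There is a Banach space $X$ with separable dual such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Z$ is linearly isometric to a $1$-complemented subspace of $X$;
\item every closed subspace of $X$ of finite codimension is linearly isometric to $X$;
\item every quotient of $X$ by a finite-dimensional subspace is linearly isometric to $X$.
\end{enumerate}
If $Z$ is reflexive, or isomorphic to a Hilbert space, then $X$ can be chosen with the same property.
\end{theorem}

In particular, the hypothesis of Problem~\ref{prob:main} implies neither reflexivity, nor finite cotype, nor the approximation property.

The answer remains negative for congruent sections. Two subsets of a Hilbert space are called \emph{congruent} if one is mapped onto the other by a unitary operator between their closed linear spans. A \emph{symmetric convex body} is the closed unit ball of an equivalent norm, and it is an \emph{ellipsoid} if that norm comes from an inner product.

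\begin{theorem}\label{thm:convex}
Let $B$ be the unit ball of $\ell_2$ and let $\varepsilon>0$. There is a symmetric convex body $K$ with $B\subset K\subset(1+\varepsilon)B$ which is not an ellipsoid and has the following property. For every closed subspace $Y\subset\ell_2$ of finite codimension, both $K\cap Y$ and the orthogonal projection of $K$ onto $Y$ are congruent to $K$. The norm defined by $K$ can be taken uniformly convex and uniformly smooth.
\end{theorem}

Both theorems are consequences of a transitivity statement in a larger space.

\begin{theorem}\label{thm:flag}
Let $Z$ have separable dual. There are a Banach space $\cX$ with separable dual and closed subspaces $\cX^-\subset\cX^+$ of $\cX$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $Z$ is linearly isometric to a $1$-complemented subspace of $\cX^+/\cX^-$.
\item If $\cX^-\subset Y^-\subset Y^+\subset\cX^+$ are closed subspaces, and $Y^-/\cX^-$ and $\cX^+/Y^+$ are finite-dimensional, then some linear isometry $V$ of $\cX$ onto itself satisfies $V\cX^-=Y^-$ and $V\cX^+=Y^+$.
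\end{enumerate}
If $Z$ is reflexive, then $\cX$ can be chosen reflexive. If $Z$ has a Hilbert norm with $|z|\leq\|z\|\leq\lambda|z|$, then $\cX$ can be chosen to have a Hilbert norm that satisfies the same inequalities and is preserved by the maps $V$.
\end{theorem}

In the proof of Lu and Yang \cite{LY}, nearby hyperplanes are identified by exact isometries that are close to the inclusion in operator norm, and a degree argument then gives rigidity. Our isometries are only required to be close to the identity on a prescribed finite set. This leaves infinitely many directions in which an error can be absorbed.

We build $\cX$ as the limit of a chain of complemented subspaces with an extension property, in the manner of Fra\"iss\'e; see Kubi\'s \cite{Kubis}, and Garbuli\'nska \cite{Garbulinska} for chains of $1$-complemented subspaces. Each member of the chain carries a pair of subspaces. The extension property survives when this pair is changed in one member. This gives Theorem~\ref{thm:flag}(ii) for countably many pairs $(Y^-,Y^+)$.

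To reach all pairs, we correct almost isometries by exact embeddings into a larger space. This idea is due to Kubi\'s and Solecki \cite{KS}, who used it to reprove Lusky's theorem \cite{Lusky} on the uniqueness of the Gurarii space; it is also used in \cite{Garbulinska}. The limit spaces in those papers contain $\ell_1$, so their functionals cannot be approximated in norm from a countable set. We need a correction that keeps the dual separable. Lemma~\ref{lem:correction} provides one by placing two almost equal norms at a small angle to each other, with $\ell_2$-estimates whose constants survive composition and amalgamation. The required isometry is then an infinite product of small moves.

The paper has the following structure. Section~\ref{sec:preliminaries} introduces flagged spaces and their chains. Section~\ref{sec:construction} proves the correction lemma, constructs $\cX$ and produces its isometries. Section~\ref{sec:proofs} deduces the three theorems.

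\vskip 20pt
\section{\bf Preliminaries}\label{sec:preliminaries}

The scalar field is either real or complex, and in the real case ``unitary'' means ``orthogonal''. All maps are linear and all subspaces are closed.

We work in two settings in parallel.
\begin{itemize}
\item[(G)] A \emph{space} is a Banach space $(E,\|\cdot\|)$ with separable dual. Here we put $\lambda=1$.
\item[(H)] A number $\lambda\geq1$ is fixed. A \emph{space} is a separable Hilbert space $(E,|\cdot|)$ with a second norm satisfying $|e|\leq\|e\|\leq\lambda|e|$.
\end{itemize}
Operator norms always refer to $\|\cdot\|$. An \emph{isometry} preserves $\|\cdot\|$, and in setting (H) it also preserves $|\cdot|$.

For a space $E$, let $\Gamma(E)$ be the group of invertible bounded operators $S$ on $E$ such that $S-I$ has finite rank. In setting (H) we also require $S$ to be unitary. Since $E$ and $E^*$ are separable, $\Gamma(E)$ is separable in the operator norm.

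\subsection{Flagged spaces and arrows}\

A \emph{flag} in a space $E$ is a pair of subspaces $E^-\subset E^+$. A \emph{flagged space} is a space together with a flag.

\begin{definition}\label{def:arrow}
An \emph{arrow} from a flagged space $E$ to a flagged space $F$ is a pair $(i,W)$ with the following properties. The map $i:E\to F$ is an isometry, $W$ is a subspace with $F=iE\oplus W$, and
\begin{equation}\label{eq:split}
F^\pm=iE^\pm\oplus W^\pm,\qquad\text{where } W^\pm=F^\pm\cap W.
\end{equation}
In setting (G), there is a norm $\nu$ on $W$ such that
\begin{equation}\label{eq:G}
\|e\|^2+\nu(w)^2\leq\|ie+w\|^2\leq\|e\|^2+24\,\nu(w)^2,\qquad e\in E,\ w\in W.
\end{equation}
In setting (H), we have $W=(iE)^\perp$ and
\begin{equation}\label{eq:H}
\|e\|\leq\|ie+w\|,\qquad e\in E,\ w\in W.
\end{equation}
\end{definition}

We call $W$ the \emph{complement} of the arrow. We often denote an arrow by its first entry, but equality of arrows includes equality of complements. The pair $(I,\{0\})$ is an arrow $E\to E$, and $(0,E)$ is an arrow $\{0\}\to E$.

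The \emph{composition} of $(i,W):E\to F$ and $(j,W'):F\to G$ is $(ji,jW\oplus W')$. It is again an arrow. Indeed, \eqref{eq:split} holds with
\begin{equation}\label{eq:composite}
(jW\oplus W')^\pm=jW^\pm\oplus W'^{\,\pm}.
\end{equation}
Inequality \eqref{eq:H} is immediate, and \eqref{eq:G} holds, with the same constant $24$, for the norm
\[
jw+w'\longmapsto\bigl(\nu(w)^2+\nu'(w')^2\bigr)^{1/2}.
\]

\subsection{Amalgamation and change of flag}\

\begin{lemma}\label{lem:amalgam}
For any arrows $a_1:E\to F_1$ and $a_2:E\to F_2$, there are a flagged space $G$ and arrows $b_1:F_1\to G$ and $b_2:F_2\to G$ with $b_1a_1=b_2a_2$.
\end{lemma}

\begin{proof}
Write $F_k=E\oplus W_k$ for $k=1,2$. Put $G=E\oplus W_1\oplus W_2$ and $G^\pm=E^\pm\oplus W_1^\pm\oplus W_2^\pm$. Let $b_1$ and $b_2$ be the inclusions, with complements $W_2$ and $W_1$. Both compositions are the inclusion of $E$ with complement $W_1\oplus W_2$. It remains to define the norm of $z=e+w_1+w_2$.

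In setting (G), put
\[
\|z\|^2=\max\bigl\{\|e+w_1\|^2+\nu_2(w_2)^2,\ \|e+w_2\|^2+\nu_1(w_1)^2\bigr\}.
\]
By \eqref{eq:G}, the second entry is at most
\[
\|e\|^2+24\,\nu_2(w_2)^2+\nu_1(w_1)^2\leq\|e+w_1\|^2+24\,\nu_2(w_2)^2.
\]
Hence $b_1$ is an isometry and satisfies \eqref{eq:G} with the norm $\nu_2$.

In setting (H), take the direct sum to be orthogonal and put
\[
\|z\|=\max\bigl\{|z|,\ \|e+w_1\|,\ \|e+w_2\|\bigr\}.
\]
Then $|z|\leq\|z\|\leq\lambda|z|$. Also $\|z\|\geq\|e+w_1\|$, with equality for $w_2=0$ by \eqref{eq:H}. Thus $b_1$ is an arrow. In both settings, so is $b_2$ by symmetry.
\end{proof}

Conditions \eqref{eq:G} and \eqref{eq:H} do not involve the flags. Let $(i,W):E\to F$ be an arrow, and let $\widetilde E$ be the space $E$ with any other flag. Let $\widetilde F$ be the space $F$ with the flag
\[
\widetilde F^\pm=i\widetilde E^\pm\oplus W^\pm.
\]
Then $(i,W)$ is also an arrow $\widetilde E\to\widetilde F$, with the same subspaces $W^\pm$. We call it the \emph{induced arrow}.

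For $S\in\Gamma(E)$, let $E_S$ denote the space $E$ with the flag $(SE^-,SE^+)$. Define $S\oplus I\in\Gamma(F)$ by $ie+w\mapsto iSe+w$. If $\widetilde E=E_S$, then $\widetilde F=F_{S\oplus I}$.

\subsection{Chains and their limits}\

A \emph{chain} is a sequence of arrows $E_k\to E_{k+1}\to\cdots$. For $n\geq m\geq k$, let $\iota_{m,n}:E_m\to E_n$ be the composite arrow and let $W_{m,n}$ be its complement. We regard the maps $\iota_{m,n}$ as inclusions. The \emph{limit} of the chain is the completion $\cX$ of $\bigcup_nE_n$, with the flag
\[
\cX^\pm=\overline{\textstyle\bigcup_nE_n^\pm}.
\]
The projections of $E_n$ onto $E_m$ along $W_{m,n}$ are compatible and have norm at most one. They define a contractive projection $P_m$ of $\cX$ onto $E_m$. By \eqref{eq:split},
\begin{equation}\label{eq:limit-flag}
\cX^\pm=E_m^\pm\oplus(\cX^\pm\cap\ker P_m),\qquad
\cX^\pm\cap\ker P_m=\overline{\textstyle\bigcup_nW_{m,n}^\pm}.
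\end{equation}

\begin{lemma}\label{lem:limit}
The limit $\cX$ is a space of the given setting, and it is reflexive if all $E_n$ are reflexive. For $x\in\cX$ and $\varphi\in\cX^*$, we have $P_nx\to x$ and $P_n^*\varphi\to\varphi$ in norm.
\end{lemma}

\begin{proof}
Write $W_n=W_{n,n+1}$. In setting (H), $\cX$ is the Hilbert sum of $E_k,W_k,W_{k+1},\ldots$, and the inequalities between the two norms pass to the completion. In setting (G), let $\nu_n$ be a norm on $W_n$ as in \eqref{eq:G}. By induction,
\[
\|e\|^2+\sum_n\nu_n(w_n)^2\leq\Bigl\|e+\sum_nw_n\Bigr\|^2\leq\|e\|^2+24\sum_n\nu_n(w_n)^2
\]
for all finite sums with $e\in E_k$ and $w_n\in W_n$.

In both cases, $\cX$ is isomorphic to an $\ell_2$-sum of spaces with separable duals, and the $P_n$ correspond to the partial sum projections. The dual of an $\ell_2$-sum is the $\ell_2$-sum of the duals, and all assertions follow.
\end{proof}

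\vskip 20pt
\section{\bf The limit space and its isometries}\label{sec:construction}

This section leads up to Theorem~\ref{thm:transitive}, by which the effect of any element of $\Gamma(\cX)$ on the limit flag can also be achieved by an isometry. We prove the correction lemma, build it into the extension property of a chain, and then pass from countably many perturbations to all of them.

\subsection{The correction of almost isometries}\

\begin{lemma}\label{lem:correction}
Let $E$ be a flagged space, let $0<\delta\leq1/8$, and let $S\in\Gamma(E)$ satisfy $\|S\|,\|S^{-1}\|\leq1+\delta$. Then there are a flagged space $G$ and arrows $i:E\to G$ and $j:E_S\to G$ such that
\[
\|i-jS\|\leq6\lambda\sqrt\delta.
\]
\end{lemma}

\begin{proof}
The linear construction is common to both settings, and we treat the norms separately.

\textbf{Step 1.} Place two copies of $E$ at a small angle.

Put $s=\sqrt{8\delta}$ and $c=\sqrt{1-s^2}$. Then $c\leq1-4\delta$ and $1-c\leq s$. Let $G=E\oplus E$ and $G^\pm=E^\pm\oplus E^\pm$. For $z=(x,y)\in G$, introduce the rotated coordinates
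\[
x'=cx+sy,\qquad y'=-sx+cy,
\]
so that $x=cx'-sy'$ and $y=sx'+cy'$. Define
\begin{align*}
ie&=(e,0),& W&=\{(0,e):e\in E\},\\
j(Se)&=(ce,se),& W'&=\{(-se,ce):e\in E\}.
\end{align*}
Then
\[
z=ix+(0,y)=j(Sx')+(-sy',cy'),
\]
and $G=iE\oplus W=jE\oplus W'$. We have $x,y\in E^\pm$ if and only if $x',y'\in E^\pm$. Hence \eqref{eq:split} holds for $(i,W)$ on $E$ and for $(j,W')$ on $E_S$. Note that
\begin{equation}\label{eq:difference}
ie-jSe=\bigl((1-c)e,-se\bigr).
\end{equation}
Write $\|e\|'=\|Se\|$. Each of the norms $\|\cdot\|$ and $\|\cdot\|'$ is at most $1+\delta$ times the other.

\textbf{Step 2.} Define the norm in setting (H).

Put $|z|^2=|x|^2+|y|^2=|x'|^2+|y'|^2$ and
\[
\|z\|=\max\bigl\{|z|,\ \|x\|,\ \|x'\|'\bigr\}.
\]
Since $S$ is unitary, $|e|\leq\|e\|'\leq\lambda|e|$, and so $|z|\leq\|z\|\leq\lambda|z|$. The maps $i$ and $j$ preserve $|\cdot|$, and $W$ and $W'$ are the orthogonal complements of their ranges.

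If $y=0$, then $\|x'\|'=c\|x\|'\leq c(1+\delta)\|x\|\leq\|x\|$, and hence $\|z\|=\|x\|$. In the same way, $y'=0$ gives $\|z\|=\|x'\|'=\|Sx'\|$. Thus $i$ and $j$ are isometries. They satisfy \eqref{eq:H} by the definition of the norm. Finally, \eqref{eq:difference} gives
\[
\|ie-jSe\|\leq\sqrt2\,\lambda s|e|\leq4\lambda\sqrt\delta\,\|e\|.
\]

\textbf{Step 3.} Define the norm in setting (G).

Put
\[
\alpha(z)=\|x\|^2+\tfrac18\|y\|^2,\qquad
\beta(z)=(\|x'\|')^2+\tfrac18(\|y'\|')^2,\qquad
\|z\|^2=\max\{\alpha(z),\beta(z)\}.
\]
Let $a=\|x\|$ and $b=\|y\|$. Using $2csab\leq\frac12s^2a^2+2c^2b^2$, we find
\[
(ca+sb)^2\leq\bigl(1-\tfrac12s^2\bigr)a^2+2b^2.
\]
We also have $(sa+cb)^2\leq2s^2a^2+2b^2$. Since $s^2=8\delta$, it follows that
\begin{align*}
\beta(z)&\leq(1+\delta)^2\bigl((ca+sb)^2+\tfrac18(sa+cb)^2\bigr)\\
&\leq(1+\delta)^2\bigl((1-2\delta)a^2+\tfrac94b^2\bigr)\leq a^2+3b^2.
\end{align*}
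The last step uses $(1+\delta)^2(1-2\delta)\leq1$ and $\frac94(1+\delta)^2\leq\frac{729}{256}<3$. Therefore
\begin{equation}\label{eq:two-sided}
\|x\|^2+\tfrac18\|y\|^2\leq\|z\|^2\leq\|x\|^2+3\|y\|^2.
\end{equation}
This shows that $i$ is an isometry, and it is \eqref{eq:G} for the norm $\nu(0,y)=\|y\|/\sqrt8$. The same computation, with the two norms and the two coordinate systems exchanged, gives
\[
(\|x'\|')^2+\tfrac18(\|y'\|')^2\leq\|z\|^2\leq(\|x'\|')^2+3(\|y'\|')^2.
\]
Hence $(j,W')$ is an arrow as well. By \eqref{eq:difference} and \eqref{eq:two-sided},
\[
\|ie-jSe\|^2\leq\bigl((1-c)^2+3s^2\bigr)\|e\|^2\leq32\,\delta\|e\|^2.\qedhere
\]
\end{proof}

\subsection{Saturated chains}\

Our spaces may be infinite-dimensional, so we first restrict attention to countably many of them.

\begin{lemma}\label{lem:family}
Any finite set of flagged spaces is contained in a countable family $\cC$ of flagged spaces and arrows between them, equipped with countable sets $\Gamma_0(E)\subset\Gamma(E)$ for $E\in\cC$, such that the following hold.
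\begin{enumerate}[label=\textup{(C\arabic*)}]
\item $\cC$ is closed under composition. It contains $\{0\}$, and for each $E\in\cC$ it contains the identity arrow of $E$ and the arrow $\{0\}\to E$.
\item If the arrows $a_1,a_2$ in Lemma~\ref{lem:amalgam} belong to $\cC$, then $b_1,b_2$ can be found in $\cC$.
\item If $E\to F$ belongs to $\cC$, and $\widetilde E\in\cC$ differs from $E$ only in its flag, then the induced arrow $\widetilde E\to\widetilde F$ belongs to $\cC$.
\item $\Gamma_0(E)$ is dense in $\Gamma(E)$. If $S\in\Gamma_0(E)$, then $E_S\in\cC$, and $S\oplus I\in\Gamma_0(F)$ for every arrow $E\to F$ in $\cC$.
\item If $S\in\Gamma_0(E)$ and a rational $\delta$ satisfy the hypotheses of Lemma~\ref{lem:correction}, then the arrows $i,j$ can be found in $\cC$.
\end{enumerate}
If the given spaces are reflexive, all spaces in $\cC$ can be taken reflexive.
\end{lemma}

\begin{proof}
Start from the given set. Suppose that countably many spaces, arrows and operators have been collected. Applied to these, conditions (C1)--(C5) call for countably many further spaces, arrows and operators, which exist by Lemmas~\ref{lem:amalgam} and~\ref{lem:correction} and the separability of $\Gamma(E)$. Add them and repeat. Each instance of a condition has finitely many inputs, so the union over all steps satisfies (C1)--(C5). Every new space is isomorphic to a finite direct sum of subspaces of earlier ones, so reflexivity is preserved.
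\end{proof}

Fix such a family $\cC$.

\begin{definition}
A chain $(E_n)$ of arrows in $\cC$ is \emph{saturated} if, for every $m$ and every arrow $a:E_m\to F$ in $\cC$, there are $n\geq m$ and an arrow $b:F\to E_n$ in $\cC$ with $ba=\iota_{m,n}$.
\end{definition}

Composing $b$ with further arrows of the chain, we may take $n$ as large as we please. The next two lemmas are standard in Fra\"iss\'e theory \cite{Kubis}, and we recall the short arguments.

\begin{lemma}\label{lem:existence}
Every $E_0\in\cC$ is the first term of a saturated chain.
\end{lemma}

\begin{proof}
Choose a sequence $(m_n,a_n)_{n\geq0}$ in which each pair consisting of a nonnegative integer and an arrow of $\cC$ occurs infinitely often. Suppose the chain is defined up to $E_n$. If $m_n\leq n$ and $a_n$ has domain $E_{m_n}$, apply (C2) to $\iota_{m_n,n}$ and $a_n$. This gives the next arrow $E_n\to E_{n+1}$, together with an arrow $b$ such that $ba_n=\iota_{m_n,n+1}$. Otherwise let the next arrow be the identity. The resulting chain is saturated.
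\end{proof}

\begin{lemma}\label{lem:uniqueness}
Let $(E_n)$ and $(F_n)$ be saturated chains. Every arrow $E_m\to F_n$ in $\cC$ extends to a surjective isometry between the limits that maps flag onto flag. At least one such arrow exists.
\end{lemma}

\begin{proof}
Call the given arrow $a_0:E_{m_0}\to F_{n_0}$. Using the saturation of the two chains alternately, we obtain strictly increasing indices and arrows
\[
b_r:F_{n_r}\to E_{m_{r+1}},\qquad a_{r+1}:E_{m_{r+1}}\to F_{n_{r+1}}
\]
in $\cC$ such that $b_ra_r$ and $a_{r+1}b_r$ are the inclusions. On $E_{m_r}$ we have $a_{r+1}=a_{r+1}b_ra_r=a_r$, and similarly $b_{r+1}$ extends $b_r$. Thus the two sequences define mutually inverse isometries between the unions of the chains, and hence between the limits. By \eqref{eq:split}, each of the two isometries maps the subspaces of one flag into the corresponding subspaces of the other. Being mutually inverse, they map flag onto flag.

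For the last assertion, let $E_k$ and $F_l$ be the first terms. By (C1) and (C2), there are arrows $E_k\to G$ and $F_l\to G$ in $\cC$ for some $G$. The saturation of $(F_n)$ gives an arrow $G\to F_n$ in $\cC$, which we compose with $E_k\to G$.
\end{proof}

The following observation allows us to move vectors into or out of the flag.

\begin{lemma}\label{lem:reflag}
Let $(E_n)$ be a saturated chain with limit $\cX$, and let $\widetilde E_k\in\cC$ differ from $E_k$ only in its flag. Then the induced arrows form a saturated chain $(\widetilde E_n)_{n\geq k}$. Its limit is the space $\cX$ with the flag
\begin{equation}\label{eq:new-flag}
\widetilde\cX^\pm=\widetilde E_k^\pm\oplus(\cX^\pm\cap\ker P_k).
\end{equation}
\end{lemma}

\begin{proof}
The induced arrows belong to $\cC$ by (C3), and
\begin{equation}\label{eq:induced}
\widetilde E_n^\pm=\widetilde E_m^\pm\oplus W_{m,n}^\pm,\qquad n\geq m\geq k.
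\end{equation}
Together with \eqref{eq:limit-flag}, this gives \eqref{eq:new-flag}.

Let $(i,W):\widetilde E_m\to\widetilde F$ be an arrow in $\cC$. Restore the original flag on $E_m$. By (C3), $(i,W)$ is then an arrow $E_m\to F$ in $\cC$, where $F^\pm=iE_m^\pm\oplus W^\pm$. Since $(E_n)$ is saturated, there is an arrow $(j,W'):F\to E_n$ in $\cC$ such that $ji$ is the inclusion and $jW\oplus W'=W_{m,n}$.

Now change the flag of $F$ back to that of $\widetilde F$. By (C3), $(j,W')$ becomes an arrow in $\cC$ from $\widetilde F$ to the space $E_n$ with the flag
\[
j\widetilde F^\pm\oplus W'^{\,\pm}
=\widetilde E_m^\pm\oplus jW^\pm\oplus W'^{\,\pm}
=\widetilde E_m^\pm\oplus W_{m,n}^\pm,
\]
where we used \eqref{eq:composite}. By \eqref{eq:induced}, this flagged space is $\widetilde E_n$. Hence the new chain is saturated.
\end{proof}

\subsection{From small moves to arbitrary perturbations}\

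Fix a saturated chain $(E_n)_{n\geq0}$ with limit $\cX$. Let $\cG$ be the group of surjective isometries of the space $\cX$; its elements need not preserve any flag. For a flag $\ff$ in $\cX$ and an invertible operator $T$, we write $T\ff$ for the image flag.

Call a flag in $\cX$ \emph{regular} if it is the limit flag of a saturated chain that differs from some tail $(E_n)_{n\geq k}$ only in its flags. By Lemma~\ref{lem:uniqueness}, all regular flags lie in one $\cG$-orbit. The next lemma shows that nearby regular flags are related by small moves.

\begin{lemma}\label{lem:moves}
For each regular flag $\ff$, there is a norm-dense set $D_\ff\subset\Gamma(\cX)$ such that every $S\in D_\ff$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The flag $S\ff$ is regular.
\item Suppose that $\|S-I\|,\|S^{-1}-I\|\leq\delta$ for a rational $\delta\in(0,1/8]$. Then for each finite set $A\subset\cX$ there is $U\in\cG$ with
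\[
U\ff=S\ff,\qquad\|Ux-x\|\leq8\lambda\sqrt\delta\,\|x\|\quad\text{for all }x\in A.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, $(E_n)_{n\geq k}$ denotes a saturated chain whose limit flag is $\ff$, as in the definition of regularity. Put
\[
D_\ff=\bigl\{S_0P_l+(I-P_l):\ l\geq k,\ S_0\in\Gamma_0(E_l)\bigr\}.
\]

\textbf{Step 1.} Show that $D_\ff$ is dense.

By (C4), the closure of $D_\ff$ contains $S_0P_l+(I-P_l)$ for every $S_0\in\Gamma(E_l)$. It therefore suffices to approximate a given $T\in\Gamma(\cX)$ by operators of this form.

In setting (G), write $T=I+R$. Since $R$ has finite rank, Lemma~\ref{lem:limit} gives $\|P_lRP_l-R\|\to0$. For large $l$, the operator $I+P_lRP_l$ is thus invertible, and it has the required form.

In setting (H), $T$ is a finite product of maps $x\mapsto x+(\omega-1)\ip{x}{u}u$, where $|u|=1$ and $\omega$ is a scalar of modulus one. It suffices to replace each $u$ by $P_lu/|P_lu|$ for large $l$.

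\textbf{Step 2.} Prove (i) and (ii).

Let $S=S_0P_l+(I-P_l)\in D_\ff$. For $m\geq l$, the restriction of $S$ to $E_m$, still denoted by $S$, lies in $\Gamma_0(E_m)$ by (C4). The chain induced by $(E_l)_S$ is $((E_m)_S)_{m\geq l}$. By Lemma~\ref{lem:reflag}, it is saturated and has limit flag $S\ff$. This proves (i).

For (ii), choose $m\geq l$ so large that
\[
2\|x-P_mx\|\leq\sqrt\delta\,\|x\|\qquad\text{for all }x\in A.
\]
By (C5), there are arrows $i:E_m\to G$ and $j:(E_m)_S\to G$ in $\cC$ with $\|i-jS\|\leq6\lambda\sqrt\delta$. The saturation of the new chain gives an arrow $b:G\to(E_n)_S$ in $\cC$ such that $bj$ is the inclusion. By Lemma~\ref{lem:uniqueness}, the arrow $bi:E_m\to(E_n)_S$ extends to some $U\in\cG$ with $U\ff=S\ff$.

For $e\in E_m$, we have $Ue=bie$ and $Se=bjSe$. Hence
\[
\|Ue-e\|\leq\|ie-jSe\|+\|Se-e\|\leq7\lambda\sqrt\delta\,\|e\|.
\]
For $x\in A$, it follows that
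\[
\|Ux-x\|\leq\|UP_mx-P_mx\|+2\|x-P_mx\|\leq8\lambda\sqrt\delta\,\|x\|.\qedhere
\]
\end{proof}

The bound in (ii) does not depend on $\ff$ or on $A$. This uniformity allows us to compose infinitely many moves.

\begin{theorem}\label{thm:transitive}
For every regular flag $\ff$ and every $T\in\Gamma(\cX)$, there is $V\in\cG$ with $V\ff=T\ff$.
\end{theorem}

\begin{proof}
Put $\delta_n=4^{-n-1}$ and $\varepsilon_n=8\lambda\sqrt{\delta_n}$ for $n\geq1$. Then $\sum_n\varepsilon_n<\infty$.

\textbf{Step 1.} Approximate $T\ff$ by regular flags.

We construct $T_n\in\Gamma(\cX)$, starting from $T_0=I$, such that each flag $\ff_n=T_n\ff$ is regular and the operators $R_n=TT_n^{-1}$ satisfy
\begin{equation}\label{eq:remainder}
\|R_n^{\pm1}-I\|<\delta_n,\qquad n\geq1.
\end{equation}
Given $T_n$, choose $S_n\in D_{\ff_n}$ close to $R_n$, and put $T_{n+1}=S_nT_n$. The flag $\ff_{n+1}=S_n\ff_n$ is regular by Lemma~\ref{lem:moves}(i). Since $R_{n+1}=R_nS_n^{-1}$, a sufficiently close choice of $S_n$ ensures \eqref{eq:remainder} for $n+1$. For $n\geq1$ it also ensures
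\begin{equation}\label{eq:small}
\|S_n^{\pm1}-I\|<\delta_n.
\end{equation}
By \eqref{eq:remainder}, $T_n\to T$ and $T_n^{-1}\to T^{-1}$ in norm.

\textbf{Step 2.} Follow these flags by isometries.

Let $(x_k)_{k\geq1}$ be dense in $\cX$. Since $\ff$ and $\ff_1$ are regular, there is $V_1\in\cG$ with $V_1\ff=\ff_1$. Suppose that $V_1,\ldots,V_n\in\cG$ have been chosen, with $V_n\ff=\ff_n$. By \eqref{eq:small}, we may apply Lemma~\ref{lem:moves}(ii) to $S_n$ and the finite set
\[
A_n=\{V_nx_k:1\leq k\leq n\}\cup\{V_nV_l^{-1}x_k:1\leq k,l\leq n\}.
\]
We obtain $U_n\in\cG$ with $U_n\ff_n=\ff_{n+1}$ and $\|U_nx-x\|\leq\varepsilon_n\|x\|$ for $x\in A_n$. Put $V_{n+1}=U_nV_n$. Then $V_{n+1}\ff=\ff_{n+1}$, and for $k,l\leq n$,
\begin{equation}\label{eq:increments}
\|(V_{n+1}-V_n)x_k\|\leq\varepsilon_n\|x_k\|,\qquad
\|(V_{n+1}-V_n)V_l^{-1}x_k\|\leq\varepsilon_n\|x_k\|.
\end{equation}

\textbf{Step 3.} Pass to the limit.

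By the first estimate in \eqref{eq:increments}, the isometries $V_n$ converge at every $x_k$. They therefore converge pointwise on $\cX$ to an isometry $V$. Summing the second estimate over $n\geq l$ gives
\[
\|VV_l^{-1}x_k-x_k\|\leq\|x_k\|\sum_{n\geq l}\varepsilon_n,\qquad l\geq k.
\]
Letting $l\to\infty$, we see that the closed range of $V$ contains every $x_k$. Thus $V\in\cG$. Since $\|V_n^{-1}Vx-x\|=\|Vx-V_nx\|$, the inverses $V_n^{-1}$ converge pointwise to $V^{-1}$.

The operators $T_n^{-1}V_n$ and $V_n^{-1}T_n$ preserve both subspaces of $\ff$. They converge pointwise to $T^{-1}V$ and $V^{-1}T$. As the subspaces are closed, each of them is invariant under $T^{-1}V$ and under its inverse. Hence $V\ff=T\ff$.
\end{proof}

\vskip 20pt
\section{\bf Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
For the last assertion of the theorem we work in setting (H), and otherwise in setting (G).

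\textbf{Step 1.} Construct the space.

Let $E_0=Z\oplus_2L$, where $L$ is a line spanned by a unit vector $e$. In setting (H), both norms on $E_0$ are formed as $\ell_2$-sums. Consider the three flags
\[
(\{0\},E_0),\qquad(\{0\},Z),\qquad(L,E_0)
\]
in $E_0$. Let $\cC$ be a family as in Lemma~\ref{lem:family} containing these three flagged spaces. By Lemma~\ref{lem:existence}, the first of them begins a saturated chain. Let $\cX$ be its limit, with flag $\ff=(\cX^-,\cX^+)$. By Lemmas~\ref{lem:limit} and~\ref{lem:family}, $\cX$ has separable dual, and it can be taken reflexive if $Z$ is reflexive.

By \eqref{eq:limit-flag}, we have $E_0\subset\cX^+$ and $\cX^-\subset\ker P_0$. Hence $P_0$ induces a contraction $\cX^+/\cX^-\to E_0$, which is a left inverse of the natural contraction $E_0\to\cX^+/\cX^-$. So $E_0$ is isometric to a $1$-complemented subspace of $\cX^+/\cX^-$, and the same is true of $Z$. This proves (i).

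Let $\varphi_0(x)$ be the coefficient of $e$ in $P_0x$. Lemma~\ref{lem:reflag}, applied to the other two flags in $E_0$, shows that
\[
\ff'=(\cX^-,\ \cX^+\cap\ker\varphi_0)
\qquad\text{and}\qquad
\ff''=(\cX^-\oplus L,\ \cX^+)
\]
are regular. They therefore lie in the $\cG$-orbit of $\ff$. By Theorem~\ref{thm:transitive}, so do $T\ff'$ and $T\ff''$ for every $T\in\Gamma(\cX)$.

\textbf{Step 2.} Change the flag by one dimension.

We claim that the $\cG$-orbit of $\ff$ contains every flag of the following two kinds:
\begin{enumerate}[label=(\alph*)]
\item $(\cX^-,\ \cX^+\cap\ker\varphi)$, where $\varphi\in\cX^*$ vanishes on $\cX^-$ but not on $\cX^+$;
\item $(\cX^-+\Span\{v\},\ \cX^+)$, where $v\in\cX^+\setminus\cX^-$.
\end{enumerate}
By Step~1, it suffices to write them as $T\ff'$ and $T\ff''$, respectively.

Consider setting (G). In case (a), choose $v\in\cX^+$ with $\varphi(v)=1$ and $\varphi_0(v)\neq0$, and put
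\[
Tx=x+\bigl(\varphi_0(x)-\varphi(x)\bigr)v.
\]
This operator is invertible, because $1+(\varphi_0-\varphi)(v)\neq0$, and it satisfies $\varphi\circ T=\varphi_0$. In case (b), neither $e$ nor $v$ lies in $\cX^-$. We can thus choose $\psi\in\cX^*$ vanishing on $\cX^-$ with $\psi(e)=1$ and $\psi(v)\neq0$. Put
\[
Tx=x+\psi(x)(v-e).
\]
This operator is invertible, because $1+\psi(v-e)\neq0$, and it satisfies $Te=v$. In both cases $T$ fixes $\cX^-$ pointwise. The operators $T-I$ and $T^{-1}-I$ take values in $\cX^+$, so $T\cX^+=\cX^+$. Hence $T$ has the required effect.

In setting (H), put $H=\cX^+\cap(\cX^-)^\perp$. Then $e\in H$ and $\varphi_0=\ip{\cdot}{e}$. The flags in (a) and (b) have the form $(\cX^-,\cX^+\cap u^\perp)$ and $(\cX^-+\Span\{u\},\cX^+)$, where $u\in H$ and $|u|=1$. Take for $T$ a unitary operator that maps $e$ to $u$ and is the identity on $\Span\{e,u\}^\perp$. This proves the claim.

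\textbf{Step 3.} Iterate.

Suppose that $\fg=V\ff$ with $V\in\cG$. Let $\fg'$ be a flag obtained from $\fg$ by shrinking the larger subspace, or enlarging the smaller one, by one dimension. Then $V^{-1}\fg'$ is of kind (a) or (b), so $\fg'$ also lies in the orbit of $\ff$. Every flag $(Y^-,Y^+)$ in (ii) is reached from $\ff$ by finitely many such changes. This proves (ii). In setting (H), the elements of $\cG$ are unitary by definition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\cX$ from Theorem~\ref{thm:flag} and put $X=\cX^+/\cX^-$. Separability of the dual, reflexivity and isomorphism to a Hilbert space all pass to subspaces and quotients. Assertion (i) is Theorem~\ref{thm:flag}(i).

A subspace of $X$ of finite codimension has the form $Y^+/\cX^-$, and a quotient of $X$ by a finite-dimensional subspace is isometric to $\cX^+/Y^-$, with $Y^\pm$ as in Theorem~\ref{thm:flag}(ii). In each case the corresponding map $V$ induces an isometry of $X$ onto that space.
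\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Choose $1<\lambda<1+\varepsilon$, and let $Z$ be the two-dimensional Hilbert space with the second norm $\|z\|=\max\{|z|,\lambda|z_1|\}$. This norm does not come from an inner product. Construct $\cX$ and $\cG$ in setting (H) as above, and put $H=\cX^+\cap(\cX^-)^\perp$.

\textbf{Step 1.} Obtain the congruences from any invariant norm.

Let $N$ be an equivalent $\cG$-invariant norm on $\cX$. For a flag $\fg=(Y^-,Y^+)$, let $K_N(\fg)$ be the orthogonal projection of $\{x\in Y^+:N(x)\leq1\}$ onto $Y^+\cap(Y^-)^\perp$. This set is weakly compact. It is the unit ball of the quotient norm induced by $N$ on $Y^+/Y^-$, when this quotient is identified with $Y^+\cap(Y^-)^\perp$. Since the elements of $\cG$ are unitary and preserve $N$,
\[
VK_N(\fg)=K_N(V\fg),\qquad V\in\cG.
\]
Put $K_N=K_N(\cX^-,\cX^+)\subset H$, and write $H=Y\oplus F$ orthogonally, with $\dim F<\infty$. Then $K_N(\cX^-,\cX^-\oplus Y)=K_N\cap Y$, while $K_N(\cX^-\oplus F,\cX^+)$ is the orthogonal projection of $K_N$ onto $Y$. By Theorem~\ref{thm:flag}(ii), both sets are congruent to $K_N$. In particular, the nonzero separable Hilbert space $H$ is infinite-dimensional, and we identify it with $\ell_2$.

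\textbf{Step 2.} Choose the norm.

For $N=\|\cdot\|$, we have $\lambda^{-1}B\subset K_N\subset B$. By Theorem~\ref{thm:flag}(i), the norm defined by $K_N$ violates the parallelogram identity.

To obtain uniform convexity and smoothness, let $\eta>0$ and put
\[
N_\eta(x)^2=\eta|x|^2+\inf_{y\in\cX}\bigl(\|y\|^2+\eta^{-1}|x-y|^2\bigr).
\]
This defines a $\cG$-invariant norm. The infimum is a convex function of $x$. After subtracting $\eta^{-1}|x|^2$, it becomes an infimum of real affine functions of $x$, and so is concave. Consequently,
\[
2\eta|h|^2\leq N_\eta(x+h)^2+N_\eta(x-h)^2-2N_\eta(x)^2\leq2(\eta+\eta^{-1})|h|^2.
\]
The choice $y=x$, and the Cauchy--Schwarz inequality applied to $\|x\|\leq\|y\|+\lambda|x-y|$, give
\begin{equation}\label{eq:smoothing}
(1+\eta\lambda^2)^{-1}\|x\|^2\leq N_\eta(x)^2\leq(1+\eta)\|x\|^2.
\end{equation}
Thus $N_\eta$ is an equivalent norm that is uniformly convex and uniformly smooth.

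These two properties, and the comparison \eqref{eq:smoothing}, pass to subspaces and quotients. For small $\eta$, the norm defined by $K_{N_\eta}$ therefore still violates the parallelogram identity, and a dilate $K$ of $K_{N_\eta}$ satisfies $B\subset K\subset(1+\varepsilon)B$. By Step~1, $K$ has all the required properties.
\end{proof}

\begin{remark}
A trace of this phenomenon is visible in finite dimension. Let $a_1<\cdots<a_d$ be the geometric progression from $1/4$ to $4$, and equip $\R^d$ with the norm
\[
\|x\|=\max\Bigl\{|x|,\ \Bigl(\sum_{k=1}^da_kx_k^2\Bigr)^{1/2}\Bigr\}.
\]
By Cauchy's interlacing theorem, the restriction to a subspace of codimension $m$ has the same form in a suitable orthonormal basis, with coefficients $b_k\in[a_k,a_{k+m}]$. Any two such subspaces are thus within Banach--Mazur distance $16^{m/(d-1)}$. Yet the first and last coordinate vectors span a non-Euclidean plane that does not depend on $d$. So the error can tend to zero as $d\to\infty$, although by \cite{LY} it cannot vanish when $1\leq m\leq d-2$.
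\end{remark}

\begin{remark}
Two questions are not decided here. First, separability of the dual is used to approximate every functional in norm from a countable set, in Lemmas~\ref{lem:family} and~\ref{lem:moves}. We do not know whether a separable space with mutually isometric hyperplanes can have nonseparable dual.

Second, our isometries come from $\cX$ and move the flag $(\cX^-,\cX^+)$. We do not claim that any two hyperplanes of $X$ are related by an isometry of $X$ onto itself. Thus Theorem~\ref{thm:convex} does not solve Mazur's problem. It shows that a positive solution cannot rest on the isometry classes of finite-codimensional subspaces alone, even for uniformly convex and uniformly smooth renormings of $\ell_2$.
\end{remark}

\end{document}
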